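\documentclass{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\NS}{\mathrm{NS}_{\Q}}
\newcommand{\Sym}{\mathrm{Sym}}
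\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Quot}{\mathrm{Quot}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sgn}{\mathrm{sgn}}

\title{Homological stability for spaces of singular hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Conjecture B of Vakil and Wood predicts rational homological stability for the spaces of hypersurfaces with exactly $s$ nodes, or with exactly one singular point, in high powers of an ample line bundle, with limits independent of the line bundle. For smooth projective varieties we prove the stability statement, extend it to arbitrary isolated singularities and to complements of closures of strata, and show that the independence statement is false. The method also determines the stable cohomology of symmetric complements of smooth projective varieties, with its weight-graded Hodge structure.
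\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove rational homological stability for spaces of hypersurfaces with arbitrary prescribed singularities, and we settle Conjecture B of Vakil and Wood \cite{VW}. These spaces are the analogues in a linear system of the strata of a symmetric power and of the complements of their closures, which Kupers, Miller and Tran studied in their proof of Conjecture F \cite{KMT}. Throughout, $X$ is a connected smooth complex projective variety of dimension $n\geq 1$, and all (co)homology has rational coefficients.

We first define the spaces. A \emph{multisingularity} is a finite list $\eta=(\eta_1,\ldots,\eta_s)$ of analytic isomorphism classes of isolated hypersurface singularities in $n$ variables.

\begin{definition} Let $\eta$ be a multisingularity and $L$ a line bundle on $X$.
\begin{enumerate}[(i)]
\item The \emph{stratum} $S_\eta(L)\subset H^0(X,L)$ consists of the sections whose zero scheme has exactly $s$ singular points, of types $\eta_1,\ldots,\eta_s$.
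\item The space $W_\eta(L)$ is the complement of the closure of $S_\eta(L)$ in $H^0(X,L)$.
\item The space $Y(L)\subset H^0(X,L)$ consists of the sections whose zero scheme has exactly one singular point, of any type.
\end{enumerate}
\end{definition}

If $\eta$ is empty, $S_\eta(L)$ is the space of equations of smooth hypersurfaces. If $\eta=A_1^s$ consists of $s$ nodes, it is the space of equations of the members of a Severi variety. For $X=\bP^1$ a singularity is just a multiplicity, and after dividing by scalars we recover the strata and the symmetric complements of \cite{KMT}. Like symmetric complements, our spaces are usually not defined by local conditions. For example, a hypersurface in $W_{A_1^2}(L)$ may have a node at any point, but it may not have two nodes.

Vakil and Wood made the following conjecture. As in their motivic theorem, and in the later work on it, we take the variety to be projective.

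\begin{conjecture}[Conjecture B]
Let $L$ be ample and $s,i\geq 0$. The Betti numbers $b_i(S_{A_1^s}(L^j))$ and $b_i(Y(L^j))$ are eventually constant in $j$, and their limits do not depend on $L$.
\end{conjecture}

We prove stability for nodes, and in fact for all multisingularities. We write $\Gr_w$ for the weight $w$ graded piece of a mixed Hodge structure.

\begin{theorem}\label{main}
Let $\eta$ be a multisingularity, $L$ an ample line bundle and $i\geq 0$. For all sufficiently large $j$ we have
\[H^i(S_\eta(L^j))\cong H^i(S_\eta(L^{j+1}))\quad\text{and}\quad H^i(W_\eta(L^j))\cong H^i(W_\eta(L^{j+1})),\]
and the weight-graded pieces of the two sides are isomorphic Hodge structures. The same is true for the images of these spaces in the linear systems $|L^j|$.
\end{theorem}

The next theorem deals with the rest of the conjecture.

\begin{theorem}\label{rest} Let $L$ be an ample line bundle.
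\begin{enumerate}[(i)]
\item The Betti numbers of $Y(L^j)$ are eventually constant, and
\[\sum_{i\geq 0}\lim_{j\to\infty}b_i(Y(L^j))\,t^i=\Big(\sum_{q=0}^{2n}b_q(X)t^q\Big)\prod_{q=1}^{2n}\big(1-(-t)^{q+1}\big)^{(-1)^qb_q(X)}.\]
\item For all sufficiently large $j$ we have
\[b_1(S_{A_1}(L^j))=b_1(X)+2-\dim\langle c_1(K_X),c_1(L)\rangle,\]
where the span is taken in $H^2(X)$.
\end{enumerate}
\end{theorem}

Thus the limit is independent of $L$ for $Y(L^j)$, but not for Severi varieties. On $\bP^1\times\bP^1$ the stable first Betti number of the space of equations of one-nodal curves is $1$ for $L=\cO(1,1)$ and $0$ for $L=\cO(1,2)$.

Theorem \ref{main} follows from a general result in which singularities play no role. Fix a vector bundle $\cE\neq 0$ on $X$. Let $\Quot$ be the disjoint union of the Quot schemes of subsheaves $K\subset\cE$ of finite colength, and put $V_L=H^0(X,\cE\otimes L)$.

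\begin{definition}
An \emph{incidence condition} is a closed algebraic subset $\cA\subset\Quot$ on which the colength is bounded. Its \emph{discriminant} is the closed cone
\[\Delta_\cA(L)=\bigcup_{K\in\cA}H^0(X,K\otimes L)\subset V_L.\]
\end{definition}

Recall that $\cE\otimes L$ is \emph{$r$-jet ample} if $V_L$ surjects onto the sections of $(\cE/\fm_{x_0}\cdots\fm_{x_r}\cE)\otimes L$ for all points $x_0,\ldots,x_r\in X$, distinct or not. We say that a statement holds for \emph{sufficiently positive} $L$ if, for some $r$, it holds whenever $\cE\otimes L$ is $r$-jet ample. All high powers of an ample line bundle are sufficiently positive \cite[Proposition 2.3]{BDS}.

For $U$ locally closed in a vector space or projective space of dimension $D$, let $\sH^i(U)$ be the Borel--Moore homology group $H^{BM}_{2D-i}(U)(-D)$. This is $H^i(U)$ if $U$ is open. Finally, let $\NS\subset H^2(X)$ be the span of the first Chern classes of line bundles.

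\begin{theorem}\label{general}
Let $\cA$ and $\cA'$ be incidence conditions. Let $U(L)$ denote either $\Delta_\cA(L)\setminus\Delta_{\cA'}(L)$ or its projectivization. Fix $i$ and $w$.
\begin{enumerate}[(i)]
\item If $L$ is ample, the Hodge structure $\Gr_w\sH^i(U(L^j))$ is independent of $j$ for $j\gg0$, up to isomorphism.
\item For sufficiently positive $L$, the Hodge structure $\Gr_w\sH^i(U(L))$ depends only on $c_1(L)$. Its dimension is the value at $c_1(L)$ of a Zariski upper semicontinuous function on $\NS$.
\item The virtual Hodge structure $\sum_q(-1)^q[\Gr_w\sH^q(U(L))]$ is the same for all sufficiently positive $L$.
\end{enumerate}
\end{theorem}

No smoothness or codimension hypothesis is placed on $\cA$ or $\cA'$. Part (ii) shows what survives of the independence statement in Conjecture B: each stable Betti number is the same for all ample classes outside a proper Zariski closed subset of $\NS$. The isomorphisms in (i) are not induced by maps, and we do not give an explicit bound for $j$; see Remark \ref{limits}.

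Kupers, Miller and Tran asked for the stable homology of symmetric complements and for its mixed Hodge structure. Theorem \ref{symthm} computes the stable cohomology of the symmetric complements of $X$, and its weight-graded Hodge structure, by an explicit complex built from the cohomology ring of $X$.

\subsection{Motivic motivation and earlier work}

Conjectures B and F have a common origin. Vakil and Wood showed that the normalized classes of many such spaces converge in a completed Grothendieck ring, and they expected this to reflect homological stability. In \cite{KMT} it is asked when the two kinds of convergence are equivalent.

Our proof shows how they are related for incidence conditions. In each weight, the cohomology is computed by a complex of pure Hodge structures whose terms do not depend on $L$ and whose differential is polynomial in $c_1(L)$. The virtual Hodge structure is an Euler characteristic and does not see $L$. The Betti numbers depend on ranks, which are eventually constant along a ray but can change from one ray to another. For instance, on $\bP^1\times\bP^1$ take $S_{A_1}(\cO(j,j))$ for even $j$ and $S_{A_1}(\cO(j,2j))$ for odd $j$. The normalized virtual Hodge structures of this sequence converge, but its first Betti numbers alternate.

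The case $s=0$ of Conjecture B was proved by Tommasi for $\bP^n$ \cite{To}, and in general by Aumonier \cite{Au} and by Das and Howe \cite{DH}. Vakil and Wood report that Tommasi also treated $s\leq2$ for $\bP^n$. Aumonier's h-principle covers local conditions on jets. It has been adapted to smooth hypersurfaces with marked points by Aumonier and Das \cite{AD}, and to strata of differentials on curves by Tosteson \cite{Tos}. Aumonier and Das observed that in their model only the differential depends on $c_1(L)$. For configurations of points, Petersen \cite{Pe1} proved stability in Borel--Moore homology under very general incidence conditions, and Theorem \ref{general} is a counterpart of his result for linear systems.

We use several ideas from elsewhere. Encoding singularities by subsets of Hilbert schemes comes from enumerative geometry \cite{Go,LT,Re}. Our complexes are Hodge realizations of weight complexes in the sense of Deligne \cite{De} and Gillet and Soul\'e \cite{GS}. Section \ref{secone} uses Vassiliev's resolution \cite{Va} and a degeneration argument like that of \cite{DH}. The main new point is that one need not find a resolution which is economical in dimension, as Vassiliev's method requires. Any hypercover will do, because weights confine a given cohomology group to its first few levels, and these levels can be chosen independently of $L$.

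\subsection{Outline}

In Section \ref{secweights} we record the weight argument. In Section \ref{secinc} we construct the hypercover and prove Theorem \ref{general}. In Section \ref{secstrata} we deduce Theorem \ref{main} and prove Theorem \ref{rest}(ii). The space $Y(L)$ is not locally closed and needs a separate argument, which is given in Section \ref{secone}. Section \ref{secsym} treats symmetric complements.

\section{Compactly supported cohomology and weights}\label{secweights}

In this section we show that compactly supported cohomology near the top degree only depends on the first levels of a simplicial resolution. Varieties are reduced but may be reducible, and points are closed points.

Fix an integer $D$, which will be the dimension of the ambient space. For any variety $U$ put
\[\sH^i(U)=H^{2D-i}_c(U)^\vee(-D).\]
This agrees with the notation of the introduction, and it is covariant for proper maps. If $U$ is a finite quotient of a smooth variety of pure dimension $D-c$, Poincar\'e duality gives
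\begin{equation}\label{pd}\sH^i(U)\cong H^{i-2c}(U)(-c).\end{equation}
We call $U$ \emph{pure} if $\sH^i(U)$ is pure of weight $i$ for all $i$. Vector bundles and projective bundles over smooth projective varieties are pure, as are finite quotients of smooth projective varieties.

\begin{lemma}\label{weights}
The weights of $\sH^i(U)$ are at least $i$. If $\dim U\leq D$, they are at most $2i$.
\end{lemma}

\begin{proof}
By the long exact sequence of a closed subvariety and its complement, we may assume that $U$ is smooth and connected, of dimension $D-c$. The weights of $H^k(U)$ lie in $[k,2k]$ by \cite[8.2.4]{De}. By \eqref{pd}, those of $\sH^i(U)$ lie in $[i,2i-2c]$.
\end{proof}

\begin{definition}
Let $Z$ be open in a projective variety $\bar Z$ and let $Z'\subset Z$ be closed. A \emph{resolution} of $(Z,Z')$ consists of the preimage $Z_\bullet$ of $Z$ in a simplicial projective variety augmented over $\bar Z$, and a simplicial subvariety $Z'_\bullet$ lying over $Z'$ which is open and closed in each degree. We require that $Z_\bullet\to Z$ and $Z'_\bullet\to Z'$ satisfy cohomological descent.
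\end{definition}

Cohomological descent holds for proper hypercovers \cite[5.3.5]{De}. By proper base change it also holds if every fibre is a degreewise finite simplicial set with contractible realization. Given a resolution, the groups $\sH^w(Z_p\setminus Z'_p)=\sH^w(Z_p)/\sH^w(Z'_p)$ form a chain complex under the alternating sum of the face maps.

\begin{proposition}\label{truncate}
Let $(Z_\bullet,Z'_\bullet)$ be a resolution of $(Z,Z')$ and let $p\geq 0$. If $Z_t\setminus Z'_t$ is pure for all $t\leq p+1$, then for all $w$ there is an isomorphism of Hodge structures
\[\Gr_w\sH^{w-p}(Z\setminus Z')\cong H_p\big(\sH^w(Z_\bullet\setminus Z'_\bullet)\big).\]
\end{proposition}

\begin{proof}
By descent, $H_c^*(Z\setminus Z')$ is the relative cohomology of a pair of simplicial projective varieties. The skeletal spectral sequence of this pair is one of mixed Hodge structures \cite[8.1.15, 8.3.5, 8.3.8]{De}. After dualizing it reads
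\[E^1_{t,q}=\sH^q(Z_t\setminus Z'_t)\Longrightarrow\sH^{q-t}(Z\setminus Z'),\qquad d^r\colon E^r_{t,q}\to E^r_{t-r,q-r+1}.\]
Apply the exact functor $\Gr_w$. The entry in position $(t,q)$ then vanishes if $q>w$, by Lemma \ref{weights}. It also vanishes if $q<w$ and $t\leq p+1$, by purity. So $(p,w)$ is the only position with $q-t=w-p$ which can be non-zero, and no $d^r$ with $r\geq2$ enters or leaves it.
\end{proof}

If $\dim Z\leq D$, Lemma \ref{weights} says that $\Gr_w\sH^i(Z\setminus Z')$ vanishes unless $p=w-i$ lies in $[0,i]$. Thus $\sH^i$ is controlled by the levels $t\leq i+1$, however large their dimensions are and however singular the higher levels are.

\section{The proof for incidence conditions}\label{secinc}

In this section we prove Theorem \ref{general}. Replacing $\cA$ by $\cA\cup\cA'$ does not change $U(L)$, so we assume that $\cA'\subset\cA$. Choose $m\geq1$ such that every $K\in\cA$ contains $\fm_{x_1}\cdots\fm_{x_m}\cE$ for some points $x_1,\ldots,x_m$. Any bound for the colength has this property. We will deduce the theorem from the following proposition.

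\begin{proposition}\label{complex}
For each $w$ there are polarizable Hodge structures $\sC^w_p$ of weight $w$, for $p\geq0$, and morphisms $d_\ell\colon\sC^w_p\to\sC^w_{p-1}$ depending polynomially on $\ell\in\NS$, with $d_\ell^2=0$, such that for each $p$ and sufficiently positive $L$ we have
\[\Gr_w\sH^{w-p}(U(L))\cong H_p(\sC^w_\bullet,d_{c_1(L)}).\]
For $U(L)=\Delta_\cA(L)\setminus\Delta_{\cA'}(L)$ it suffices that $\cE\otimes L$ is $m(p+2)$-jet ample.
\end{proposition}

We start with a simplicial variety that does not involve $L$. For $p\geq1$, a \emph{boundary} in a simplicial variety $B_\bullet$ is a tuple $(b_0,\ldots,b_p)$ of points of $B_{p-1}$ with $d_ub_t=d_{t-1}b_u$ for $u<t$. There is no condition when $p=1$.

\begin{lemma}\label{base}
There are a simplicial variety $B_\bullet$ with smooth projective terms, morphisms $B_p\to\Quot$ written $b\mapsto K_b$, and a degreewise open and closed simplicial subvariety $B'_\bullet$, with the following properties.
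\begin{enumerate}[(a)]
\item The images of $B_0$ and $B_0'$ in $\Quot$ are $\cA$ and $\cA'$.
\item We have $K_b\subset K_{d_tb}$ and $K_{s_tb}=K_b$ for all faces $d_t$ and degeneracies $s_t$.
\item Every boundary $(b_0,\ldots,b_p)$ is the tuple of faces of some $b\in B_p$ with $K_b=K_{b_0}\cap\cdots\cap K_{b_p}$. If all $b_t$ lie in $B'_{p-1}$, then $b\in B'_p$.
\item For $b\in B_p$ we have $I\cE\subset K_b$, where $I$ is a product of $m(p+1)$ maximal ideals.
\end{enumerate}
\end{lemma}

\begin{proof}
The containments below are all closed conditions, since each expresses the fibrewise vanishing of a map to a flat family of sheaves of finite length. By a desingularization we mean the disjoint union of projective resolutions of the irreducible components.

Let $T_0\subset\cA\times X^m$ be defined by $\fm_{x_1}\cdots\fm_{x_m}\cE\subset K$, and let $T'_0$ be its part over $\cA'$. Let $B_0'$ be a desingularization of $T'_0$, and let $B_0=N_0$ be the disjoint union of $B'_0$ and a desingularization of $T_0$. A point $b\in B_0$ determines $K_b$ and an ideal $I_b=\fm_{x_1}\cdots\fm_{x_m}$. For any simplex or boundary $c$, let $I_c$ be the product of the ideals of its vertices. We will arrange that $I_b\cE\subset K_b$ in all degrees, which gives (d).

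Suppose that the $(p-1)$-truncation has been constructed. Let $M_p$ be the projective variety of boundaries $c=(b_0,\ldots,b_p)$, and put
\[T_p=\{(c,K)\in M_p\times\Quot\;:\;I_c\cE\subset K\subset K_{b_0}\cap\cdots\cap K_{b_p}\}.\]
The first containment bounds the colength of $K$, so $T_p$ is projective. Let $N_p$ be a desingularization of $T_p$. By the standard construction of split simplicial objects \cite[6.2]{De}, the map $N_p\to M_p$ extends the truncation to degree $p$, with
\[B_p=N_p\sqcup\bigsqcup_{[p]\twoheadrightarrow[q],\ q<p}N_q.\]
On each summand we use the given map to $\Quot$. On $N_p$, property (b) and the containment $I_b\cE\subset K_b$ hold by definition. On the degenerate summands they follow from the simplicial identities and induction.

For (c), note that $I_c\cE\subset I_{b_t}\cE\subset K_{b_t}$ for all $t$. Hence $(c,\bigcap_tK_{b_t})$ is a point of $T_p$, and it lifts to $N_p$. Finally, let $B'_p$ consist of the simplices all of whose vertices lie in $B'_0$.
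\end{proof}

For a line bundle $L$ define closed subvarieties
\[Z_p(L)=\{(b,f)\in B_p\times V_L\;:\;f\in H^0(K_b\otimes L)\},\]
and let $Z'_p(L)$ be the part over $B'_p$. By (b), these form simplicial varieties.

\begin{lemma}\label{hyper}
For every $L$, the pair $(Z_\bullet(L),Z'_\bullet(L))$ is a resolution of $(\Delta_\cA(L),\Delta_{\cA'}(L))$. The same holds after projectivizing.
\end{lemma}

\begin{proof}
The required compactifications are obtained by taking closures in $\bP(V_L\oplus\C)$. All structure maps are proper, and $Z_0(L)\to\Delta_\cA(L)$ is surjective by (a). A point of the $p$-th term of the $(p-1)$-coskeleton over $\Delta_\cA(L)$ is a boundary $(b_0,\ldots,b_p)$ together with a section $f$ lying in every $H^0(K_{b_t}\otimes L)$. By (c) it lifts to $Z_p(L)$. So $Z_\bullet(L)$ is a proper hypercover. The same argument applies to $Z'_\bullet(L)$ and to the projectivizations.
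\end{proof}

We next describe how the face maps depend on $L$. Let $C$ be a connected component of $B_p$. Let $\cQ_C$ be the quotient of $\cE$ on $C\times X$ classified by $b\mapsto K_b$, and let $\nu(C)$ be its length. Pushing $\cQ_C\otimes L$ forward along $\pi\colon C\times X\to C$ gives a vector bundle $L_C$ of rank $\nu(C)$, with fibres $H^0((\cE/K_b)\otimes L)$.

Let $g\colon C\to C'$ be the restriction of a face map. As $C$ is reduced, (b) gives a surjection $L_C\to g^*L_{C'}$. Its kernel $N_g(L)$ is a vector bundle of rank $e(g)=\nu(C)-\nu(C')$.

\begin{lemma}\label{grr}
There are polynomial maps $c_u(g,-)\colon\NS\to H^{2u}(C)$, with values in Hodge classes, such that $c_u(N_g(L))=c_u(g,c_1(L))$ for all $L$.
\end{lemma}

\begin{proof}
The support of $\cQ_C$ is finite over $C$, so Grothendieck--Riemann--Roch gives
\[\mathrm{ch}(L_C)=\pi_*\big(\mathrm{ch}(\cQ_C)\,\mathrm{td}(X)\,e^{c_1(L)}\big).\]
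Chern classes are polynomials in the components of $\mathrm{ch}(N_g(L))=\mathrm{ch}(L_C)-g^*\mathrm{ch}(L_{C'})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{complex}]
First let $U(L)=\Delta_\cA(L)\setminus\Delta_{\cA'}(L)$ and $D=\dim V_L$. Define
\[\sC^w_p=\bigoplus_{C}H_{2\nu(C)-w}(C)(-\nu(C)),\]
where $C$ runs over the components of $B_p\setminus B'_p$. Let $d_\ell$ be the alternating sum, over the face maps $g$, of the maps
\begin{equation}\label{diff}a\longmapsto g_*\big(c_{e(g)}(g,\ell)\cap a\big),\end{equation}
omitting those which land in $B'_{p-1}$.

Suppose that $\cE\otimes L$ is $m(p+2)$-jet ample and that $C$ is a component of $B_t$ with $t\leq p+1$. By (d), the map $V_L\otimes\cO_C\to L_C$ is surjective. So the part $Z_C$ of $Z_t(L)$ over $C$ is a vector bundle of rank $D-\nu(C)$. It is therefore pure, and the Thom isomorphism identifies $\sH^w(Z_C)$ with $H_{2\nu(C)-w}(C)(-\nu(C))$.

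A face map factors as $Z_C\hookrightarrow g^*Z_{C'}\to Z_{C'}$. The first map is the inclusion of a subbundle with quotient $N_g(L)$, so it induces the cap product with the top Chern class of $N_g(L)$. The second induces $g_*$. Hence the face map induces \eqref{diff} with $\ell=c_1(L)$. The isomorphism now follows from Lemma \ref{hyper} and Proposition \ref{truncate}.

In the projective case we argue in the same way with the projective bundles $\bP Z_C$. Let $\zeta$ be the hyperplane class and put
\[\sC^w_p=\bigoplus_C\bigoplus_{t\geq0}H_{2\nu(C)-w+2t}(C)(-\nu(C)-t)\,\zeta^t.\]
This is a finite sum. By the projective bundle formula, $\sH^w(\bP Z_C)$ is the sum of the terms of $C$ with $t<\dim V_L-\nu(C)$. For sufficiently positive $L$ this includes all non-zero terms in the finitely many levels that we use. The normal bundle of $\bP Z_C$ in $\bP(g^*Z_{C'})$ is $N_g(L)\otimes\cO(1)$, so \eqref{diff} is replaced by
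\[a\,\zeta^t\longmapsto\sum_{u=0}^{e(g)}g_*\big(c_{e(g)-u}(g,\ell)\cap a\big)\,\zeta^{t+u}.\]

In both cases, $d_\ell^2$ vanishes in a given degree when $\ell$ is the class of a sufficiently positive line bundle. Such classes are Zariski dense in $\NS$, because they include all large multiples of every integral ample class. Hence $d_\ell^2=0$ for all $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Polarizable Hodge structures form a semisimple category. So the isomorphism class of $H_p(\sC^w_\bullet,d_\ell)$ is determined by the ranks $\rho_{S,p}(\ell)$ and $\rho_{S,p+1}(\ell)$, where $\rho_{S,t}(\ell)$ is the rank of the map induced by $d_\ell$ on $\Hom(S,\sC^w_t)$, and $S$ runs over the finitely many simple constituents of $\sC^w_p$. These are ranks of matrices with polynomial entries. They are Zariski lower semicontinuous, and on any line they are constant outside a finite set. Together with Proposition \ref{complex} for $p=w-i$, this proves (i) and (ii).

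For (iii) we may assume that $w\geq0$. Put $P=\lfloor w/2\rfloor+1$. By Lemma \ref{weights}, the group $\Gr_w\sH^{w-p}(U(L))$ vanishes unless $0\leq p<P$. So for sufficiently positive $L$ the complex is exact in degree $P$, and
\[\rho_{S,P}(c_1(L))+\rho_{S,P+1}(c_1(L))=\dim\Hom(S,\sC^w_P).\]
By Zariski density, some such $L$ maximizes both ranks. Hence every such $L$ does, and $\rho_{S,P}(c_1(L))$ is independent of $L$. The alternating sum of the homology groups in degrees less than $P$ is determined by these ranks and the chain groups.
\end{proof}

\begin{remark}\label{limits}
The range in which Proposition \ref{complex} applies to $\Delta_\cA(L)\setminus\Delta_{\cA'}(L)$ is linear. However, $j$ must also avoid the finitely many values at which a rank drops, and we have not bounded these. We make no claim about the extension classes of the weight filtration. Rational coefficients are necessary, since the integral homology of the space of equations of smooth plane curves does not stabilize \cite{Au}.
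\end{remark}

\section{The proof for strata of singular hypersurfaces}\label{secstrata}

In this section and the next we take $\cE=\cO_X$, so that $\Quot$ is the Hilbert scheme of points. For $f\in V_L$, let $\Sing(f)$ be the subscheme defined by $f$ and its first derivatives. Let $\tau(f)\leq\infty$ be its length. We will deduce Theorem \ref{main} from the following proposition.

\begin{proposition}\label{strata}
Let $\eta$ be a multisingularity. There are incidence conditions $\cA$, $\cA'$, $\cA''$ and an integer $c$ such that for sufficiently positive $L$:
\begin{enumerate}[(i)]
\item $S_\eta(L)=\Delta_\cA(L)\setminus\Delta_{\cA'}(L)$;
\item the closure of $S_\eta(L)$ is $\Delta_{\cA''}(L)$;
\item there is a morphism from a smooth variety of pure dimension $\dim V_L-c$ to $S_\eta(L)$ which is a homeomorphism, and likewise after projectivizing.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{singscheme}
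For every closed subset $\cT\subset\Hilb^\tau(X)$ there is an incidence condition $\cA(\cT)$ such that, for all $L$, the discriminant $\Delta_{\cA(\cT)}(L)$ is the set of $f$ for which $\Sing(f)$ contains a member of $\cT$.
\end{lemma}

\begin{proof}
For $\xi\in\Hilb^\tau(X)$, let $I_\xi^{(1)}$ be the ideal of functions which lie in $I_\xi$ together with their first derivatives. It has colength at most $(n+1)\tau$, and $\xi\subset\Sing(f)$ if and only if $f\in H^0(I^{(1)}_\xi\otimes L)$. Let $\cA(\cT)$ be the set of ideals $K$ of colength at most $(n+1)\tau$ such that $K\subset I_\xi^{(1)}$ for some $\xi\in\cT$. The containment says that local generators of $K$ and their derivatives vanish in $\cO_\xi$. This is a closed condition on $(K,\xi)$. As $\cT$ is projective, $\cA(\cT)$ is closed.
\end{proof}

In particular the set $\{f:\tau(f)>\tau\}$ is closed, being the discriminant of $\cA(\Hilb^{\tau+1}(X))$.

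\begin{proof}[Proof of Proposition \ref{strata}]
(i) By the Mather--Yau theorem \cite{MY}, two isolated hypersurface singularities in $n$ variables are isomorphic if and only if their Tjurina algebras are. Let $\xi_\eta$ be the disjoint union of the spectra of the Tjurina algebras of $\eta_1,\ldots,\eta_s$, and let $\tau$ be its length. Then $f\in S_\eta(L)$ if and only if $\Sing(f)$ lies in the set $\cT\subset\Hilb^\tau(X)$ of subschemes isomorphic to $\xi_\eta$.

The set $\cT$ is locally closed. Indeed, a local choice of basis of $\cO_\xi$ exhibits it as the preimage of a $\mathrm{GL}_\tau$-orbit in the variety of algebra structures on $\C^\tau$. We may therefore take
\[\cA=\cA(\overline\cT),\qquad\cA'=\cA(\overline\cT\setminus\cT)\cup\cA(\Hilb^{\tau+1}(X)).\]

(ii) By finite determinacy \cite[I.2.2]{GLS}, there is a $k$ such that any germ with the same $k$-jet as a germ of type $\eta_t$ has type $\eta_t$, for each $t$. Let $\cA^\circ$ be the set of ideals
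\[K=\bigcap_{t=1}^s\big((g_t)+\fm_{x_t}^{k+1}\big),\]
where the $x_t$ are distinct and $g_t$ is a germ of type $\eta_t$ at $x_t$. Let $\cA''$ be its Zariski closure. Clearly $S_\eta(L)\subset\Delta_{\cA''}(L)$.

Let $L$ be sufficiently positive and $K\in\cA^\circ$. A general $f\in H^0(K\otimes L)$ has the $k$-jet of a unit multiple of $g_t$ at each $x_t$. It is non-singular elsewhere, because being singular at a further point imposes $n+1$ conditions and the point has $n$ parameters. So $H^0(K\otimes L)$ lies in the closure of $S_\eta(L)$. The spaces $H^0(K\otimes L)$ form a vector bundle over $\cA''$, in which the part over $\cA^\circ$ is dense. Hence all of $\Delta_{\cA''}(L)$ lies in that closure.

(iii) The $k$-jets of type $\eta_t$ form a smooth locally closed subvariety $O_t$ of the jet bundle $J^kL$. It is a bundle over $X$ whose fibre is an orbit of the contact group, so its codimension $c_t$ is independent of $L$. Let $\tilde S$ be the set of $(f,x_1,\ldots,x_s)$ such that the $x_t$ are distinct, $j^kf(x_t)\in O_t$ for all $t$, and $\tau(f)\leq\tau$. The last condition is open. For sufficiently positive $L$, evaluation of $k$-jets at $s$ distinct points is a submersion. So $\tilde S$ is smooth of pure dimension $\dim V_L-c$, with $c=\sum_t(c_t-n)$.

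The group $\Gamma$ of permutations preserving the types acts freely on $\tilde S$, and $\tilde S/\Gamma\to S_\eta(L)$ is a bijective morphism. It remains to see that $\tilde S\to S_\eta(L)$ is proper. Let $(f^u,x^u)$ be a sequence in $\tilde S$ with $f^u\to f\in S_\eta(L)$. Passing to a subsequence, we may assume that $x^u\to x$ in $X^s$ and that $\Sing(f^u)$ converges in $\Hilb^\tau(X)$. The limit is contained in $\Sing(f)$ and has the same length, so it equals $\Sing(f)$. Hence $x_1,\ldots,x_s$ are the $s$ distinct singular points of $f$.

Thus $j^kf(x_t)\in O_{\sigma(t)}$ for a permutation $\sigma$, and $O_{\sigma(t)}$ lies in the closure of $O_t$. This implies $c_{\sigma(t)}\geq c_t$, with equality only if the orbits agree. Summing over $t$ forces equality, so $(f,x)\in\tilde S$. The construction is equivariant for the free action of $\C^\times$, which gives the projective statement.
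\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $W_\eta(L)$, apply Theorem \ref{general}(i) to the incidence conditions $\{\cO_X\}$ and $\cA''$. For $S_\eta(L)$, apply it to $\cA$ and $\cA'$, and use that $H^i(S_\eta(L))\cong\sH^{i+2c}(S_\eta(L))(c)$ by \eqref{pd} and Proposition \ref{strata}(iii). In either case only finitely many weights occur in a given degree, by Lemma \ref{weights}.
\end{proof}

We now show that the limit can depend on $L$. For sufficiently positive $L$, put
\[E=\{(x,f)\in X\times V_L\;:\;x\in\Sing(f)\}.\]
This is a vector bundle over $X$ of dimension $\dim V_L-1$. The projection $E\to V_L$ is proper, so it identifies $Y(L)$ and $S_{A_1}(L)$ homeomorphically with their preimages in $E$.

\begin{proof}[Proof of Theorem \ref{rest}(ii)]
Let $L$ be sufficiently positive and put $\ell=c_1(L)$. Let $D_1\subset E$ be the locus where the Hessian of $f$ at $x$ is degenerate. The Hessian is a surjective bundle map $E\to\Sym^2\Omega_X\otimes L$. So $D_1$ is an irreducible divisor, with class $2c_1(K_X)+n\ell$ in $H^2(E)=H^2(X)$.

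Let $D_2$ be the closure of the locus where $f$ has a singular point $y\neq x$. The triples $(x,y,f)$ form a vector bundle of dimension $\dim E-1$ over the space of pairs of distinct points. For a general triple, $f$ has exactly two singular points and both are nodes. So $D_2$ is an irreducible divisor different from $D_1$.

A node is not a limit of two distinct singular points, so $S_{A_1}(L)=E\setminus(D_1\cup D_2)$. The Gysin sequence gives
\[b_1(S_{A_1}(L))=b_1(X)+2-\dim\langle[D_1],[D_2]\rangle.\]

Let $\delta$ be a reduced equation of the hypersurface of singular sections in $V_L$. Near a section whose singular points are all nodes, this hypersurface has one smooth branch for each node $x$, with tangent hyperplane $\{g:g(x)=0\}$. So at general points $(x,f)\in E$, and hence at all points, $d\delta_f\in V_L^\vee$ is a multiple of evaluation at $x$. This makes $d\delta$ a section of the pullback of $L^{-1}$ to $E$. It does not vanish on $S_{A_1}(L)$. It does vanish on $D_2$, where two branches meet. Therefore $-\ell=a[D_1]+b[D_2]$ with $b>0$, and
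\[\langle[D_1],[D_2]\rangle=\langle 2c_1(K_X)+n\ell,\ell\rangle=\langle c_1(K_X),\ell\rangle.\qedhere\]
\end{proof}

\section{The proof for hypersurfaces with one singular point}\label{secone}

In this section we prove Theorem \ref{rest}(i). The set $Y(L)$ is constructible but not locally closed, because two nodes can merge into a single singular point. So we cannot use its compactly supported cohomology, and a subset of large codimension is not automatically negligible. We will compare $Y(L)$ with a truncated Vassiliev resolution, using versality at mildly singular hypersurfaces and Artin vanishing at the others. The theorem follows from the next proposition by taking Poincar\'e series.

\begin{proposition}\label{onepoint}
Fix $N$. For sufficiently positive $L$ and $i<N$, the group $H^i(Y(L))$ is isomorphic to the degree $i$ part of
\[H^*(X)\otimes\Sym\big(H^{>0}(X)[-1]\big).\]
Here $\Sym$ is the free graded-commutative algebra, and $[-1]$ raises degrees by one.
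\end{proposition}

We regard $Y=Y(L)$ as a subspace of $E$ and put $d=\dim E$. As $Y$ is semialgebraic, its singular and sheaf cohomology agree. For $k\geq0$ let
\begin{align*}
X_k&=\{(x,y_1,\ldots,y_k)\in X^{k+1}\;:\;y_a\neq x\text{ for all }a\},\\
\Sigma_k&=\{(x,y_1,\ldots,y_k,f)\in X_k\times V_L\;:\;x,y_1,\ldots,y_k\in\Sing(f)\}.
\end{align*}
Then $\Sigma_0=E$, and the projection $p_k\colon\Sigma_k\to E$ is the $k$-th fibre power of $p_1$. The image of $p_1$ is $E\setminus Y$. Let $X_k^\circ$ and $\Sigma_k^\circ$ be the open subsets where the $y_a$ are distinct, and let $\kappa\colon\Sigma_k^\circ\to\Sigma_k$ be the inclusion. For sufficiently positive $L$, the map $\Sigma_k^\circ\to X^\circ_k$ is a vector bundle of rank
\[\rho_k=\dim V_L-(k+1)(n+1),\]
so $\Sigma_k^\circ$ is smooth of dimension $d-k$.

The group $\fS_k$ permutes the $y_a$, and a superscript $\sgn$ will denote the sign-isotypic part. Using Godement resolutions, the maps which forget one $y_a$ give an augmented \v{C}ech double complex with columns $Rp_{k*}\Q$. Antisymmetrization splits off the subcomplex with columns $(Rp_{k*}\Q)^\sgn$ as a direct summand. Let $\cF_N$ be the total complex of the columns $0\leq k\leq N$ of this summand. With $\mathbb{D}$ denoting Verdier duality, put
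\[\cK_N=\mathbb{D}(\cF_N)[-2d].\]
We obtain maps of constructible complexes $\Q_E=\cK_0\to\cK_1\to\cdots$. Let $\cG_k$ be the cone of $\cK_{k-1}\to\cK_k$. We write $D^{\geq a}$ and ${}^pD^{\geq a}$ for the standard and perverse t-structures.

\begin{lemma}\label{pieces}
For each $k\geq1$ there is an integer $r_k\geq0$ such that for sufficiently positive $L$:
\begin{enumerate}[(a)]
\item $\cG_k|_Y=0$;
\item $\cG_k\in D^{\geq k}$;
\item $\iota^!\cG_k\in D^{\geq c-r_k}$ for the inclusion $\iota$ of any smooth connected locally closed subvariety of $E$ of codimension $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every point of $\Sigma_k\setminus\Sigma_k^\circ$ is fixed by a transposition, so this subset contributes nothing to the sign part. Thus $(Rp_{k*}\Q)^\sgn=(Rp_{k*}\kappa_!\Q)^\sgn$. Dualizing gives
\[\cG_k=(Rp_{k!}R\kappa_*\Q)^\sgn[-k].\]
This implies (b). It implies (a) by base change, since the fibres of $p_k$ over $Y$ are empty.

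For (c), cover $X_k$ by $r_k+1$ affine open sets. Their preimages in $\Sigma_k$, and the intersections of these, are affine. For an affine morphism, the direct image with compact supports is left exact for the perverse t-structure \cite[4.1.2]{BBD}. By Mayer--Vietoris, $Rp_{k!}$ sends ${}^pD^{\geq0}$ to ${}^pD^{\geq-r_k}$. The complex $\Q[d-k]$ on $\Sigma^\circ_k$ is perverse and $R\kappa_*$ is left exact, so $\cG_k[d]\in{}^pD^{\geq-r_k}$. Hence $\iota^!\cG_k[d]\in D^{\geq-r_k-(d-c)}$.
\end{proof}

By (a) we have $\cK_N|_Y=\Q_Y$, so there is a restriction map $H^i(E,\cK_N)\to H^i(Y)$. We need two lemmas to show that it is an isomorphism in a range.

\begin{lemma}\label{codim}
For every $c$ there is a $T$ such that, for sufficiently positive $L$, the closed set $\{(x,f)\in E:\tau(f)>T\}$ has codimension at least $c$ in $E$.
\end{lemma}

\begin{proof}
The fibres of $E\to V_L$ have dimension at most $n$. So, after increasing $c$, it suffices to prove the same statement for $\{f\in V_L:\tau(f)>T\}$.

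By Nakayama's lemma, a germ $g$ has Tjurina number at least $k$ if and only if $(g,\partial g)+\fm^k$ has colength at least $k$. This defines a closed subset of the space of $k$-jets. Its codimension tends to infinity with $k$, as was shown by Tougeron \cite{Tou}. Indeed, adding a general multiple of $\sum_u z_u^{k+1}$ to any $k$-jet gives a germ of finite Tjurina number, so each irreducible component is cut down at some later stage.

Choose $k$ such that this codimension is at least $c+n$, and let $T\geq ck$. If $\tau(f)>T$, then $f$ has $c$ distinct singular points or a point of Tjurina number at least $k$. For sufficiently positive $L$, each of these conditions has codimension at least $c$.
\end{proof}

\begin{lemma}\label{stalk}
Fix $T$. For sufficiently positive $L$, the stalk of $\cF_T$ vanishes at every $(x,f)\in E\setminus Y$ with $\tau(f)\leq T$.
\end{lemma}

\begin{proof}
Sections near $f$ have at most $T$ singular points. So the columns with $k>T$ are acyclic near $(x,f)$, and we may use the untruncated alternating complex.

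Let $x,z_1,\ldots,z_t$ be the singular points of $f$, where $t\geq1$. The space $V_L$ surjects onto the sections of $L$ over $\Sing(f)$. This says that the map from the germ $(V_L,f)$ to the product of the bases of the semiuniversal deformations of the singularities is a submersion \cite[II.1]{GLS}. Hence $(V_L,f)$ is a product of analytic germs $B\times B'$, and over it $E$ is the disjoint union of $C\times B'$ and $B\times C'$. Here $C\to B$ and $C'\to B'$ are finite maps with central fibres $\{x\}$ and $\{z_1,\ldots,z_t\}$.

The germ of $E$ at $(x,f)$ is $C\times B'$. Over it, $\Sigma_1$ is the disjoint union of $C_1\times B'$ and $C\times C'$, where $C_1$ is the complement of the diagonal in $C\times_BC$. Filter the alternating complex by the number $a$ of points $y$ which lie in the first piece. Let $H_a$ be the cohomology of the stalk at the central point of the sign part of the direct image of $\Q$ from the $a$-th fibre power of $C_1\to C$.

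By the K\"unneth formula and proper base change for $C'\to B'$, the stalk of column $a+b$ of the $a$-th graded piece has cohomology $H_a\otimes\Lambda^b\Q^t$. Up to sign and normalization, the \v{C}ech differential is exterior multiplication by $(1,\ldots,1)\in\Q^t$. This is exact because $t\geq1$.
\end{proof}

\begin{lemma}\label{compare}
For sufficiently positive $L$, the map $H^i(E,\cK_N)\to H^i(Y)$ is an isomorphism for $i<N$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{codim} with $c=N+1+\max(0,r_1,\ldots,r_N)$, taking $T\geq N$. Partition $E$ into finitely many smooth connected locally closed subvarieties $S_1,S_2,\ldots$ such that each $S_1\cup\cdots\cup S_a$ is open, and such that $Y$ and $\{\tau>T\}$ are unions of pieces. We claim that
\[\iota^!\cK_N\in D^{\geq N+1}\quad\text{for each piece }\iota\colon S\to E\text{ disjoint from }Y.\]
If $\tau>T$ on $S$, this follows from Lemma \ref{pieces}(c) and the fact that $\iota^!\cK_0\in D^{\geq2c}$. If $\tau\leq T$ on $S$, then $\iota^!\cK_T=0$ by Lemma \ref{stalk} and duality. The cone of $\cK_N\to\cK_T$ lies in $D^{\geq N+1}$ by Lemma \ref{pieces}(b), and $\iota^!$ is left exact. So the claim holds in this case too.

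The complex $\cK_N$ has a finite filtration with graded pieces $\mathcal{P}_S=R\iota_*\iota^!\cK_N$. If $S\subset Y$, then $\mathcal{P}_S|_Y$ is the direct image of $\iota^!\cK_N$ along $S\to Y$, so $R\Gamma(E,\mathcal{P}_S)\to R\Gamma(Y,\mathcal{P}_S|_Y)$ is a quasi-isomorphism. If $S$ is disjoint from $Y$, both sides lie in $D^{\geq N+1}$ by the claim. Hence the cone of $R\Gamma(E,\cK_N)\to R\Gamma(Y,\Q)$ lies in $D^{\geq N}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{onepoint}]
By Lemma \ref{compare} and Verdier duality, $H^i(Y)$ is dual to $H_c^{2d-i}(E,\cF_N)$ for $i<N$. Identify $X_k$ with the locus $f=0$ in $\Sigma_k$. Scaling $f$ shows that compact supports in $E$ may be replaced by supports in the zero section. So the column filtration gives a spectral sequence
\[E_1^{k,q}=H^q(\Sigma_k,\Sigma_k\setminus X_k)^\sgn\Longrightarrow H_c^{k+q}(E,\cF_N),\qquad0\leq k\leq N.\]

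We first compute its $E_1$-page. Let $\pi\colon\Sigma_k\to X_k$ be the projection. By scaling again, $H^*(\Sigma_k,\Sigma_k\setminus X_k)=H^*(X_k,R\pi_!\Q)$; see \cite[3.7.5]{KS}. A transposition which fixes a point of $X_k$ acts trivially on the fibre over it. So after pushing forward to $X_k/\fS_k$, the sign parts of $R\pi_!\Q$ and of $\Q[-2\rho_k]$ are both extensions by zero from $X^\circ_k/\fS_k$, where they agree.

Moreover, $H^*(X_k)^\sgn\to H^*(X_k^\circ)^\sgn$ is an isomorphism. Indeed, it is Poincar\'e dual to a map on compactly supported cohomology whose cone is computed by $X_k\setminus X_k^\circ$, which has no sign part. It follows that restriction to $\Sigma_k^\circ$ gives isomorphisms of mixed Hodge structures
\[E_1^{k,q}\cong H^q(\Sigma^\circ_k,\Sigma^\circ_k\setminus X^\circ_k)^\sgn\cong H^{q-2\rho_k}(X_k)^\sgn(-\rho_k).\]
The map $X_k\to X$ is a fibre bundle with fibre $(X\setminus\mathrm{pt})^k$. By the Leray--Hirsch theorem, $H^*(X^{k+1})\to H^*(X_k)$ is surjective and
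\[H^*(X_k)^\sgn\cong H^*(X)\otimes\Lambda^kH^{<2n}(X),\]
where the exterior power is taken in the graded sense. In particular $E_1^{k,q}$ is pure of weight $q$.

We now show that the spectral sequence degenerates. We may compute $d_1$ after restricting to $\Sigma_k^\circ$. There, the map which forgets $y_a$ factors through an inclusion of vector bundles over $X_k^\circ$ whose quotient is the pullback of $J^1L$ along $y_a$. The Euler class of $J^1L$ lies in $H^{2n+2}(X)=0$, so $d_1=0$.

Our spectral sequence is a direct summand of the spectral sequence of the full \v{C}ech complex. The latter comes from a truncated augmented semisimplicial pair of varieties, so it is a spectral sequence of mixed Hodge structures. Suppose that $d_1,\ldots,d_{r-1}$ vanish on the summand. Then the terms of the $r$-th page of the summand are pure Hodge substructures of the $r$-th page of the full spectral sequence, and $d_r$ maps a term of weight $q$ to a term of weight $q-r+1$. So $d_r=0$ for all $r\geq2$.

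Finally, for $q=2d-i-k$ we have $q-2\rho_k=2n(k+1)-(i-k)$. By Poincar\'e duality for $X$, the dual of $E_1^{k,q}$ is the degree $i-k$ part of $H^*(X)\otimes\Lambda^kH^{>0}(X)$. Summing over $k\leq i$ gives the proposition.
\end{proof}

\section{The stable cohomology of symmetric complements}\label{secsym}

In this section we apply Proposition \ref{truncate} to the spaces of \cite{KMT}. For a partition $\lambda$ of $k$, let $W_{1^j\lambda}(X)\subset\Sym^{j+k}X$ be the complement of the closure of the set of zero-cycles with multiplicities $1^j\lambda$. Let $\lambda^+=(\lambda_1,\ldots,\lambda_r)$ be the list of parts of $\lambda$ which are at least $2$. The closure consists of the cycles $z$ such that $z\geq\sum_u\lambda_ux_u$ for some points $x_u$, distinct or not. For a fixed number of points, chain models for such spaces can be obtained from the work of Petersen \cite{Pe2}. Here we give a complex which does not involve $j$.

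Let $\cC$ be the category whose objects are the finite, possibly empty, sequences $a=(a_1,\ldots,a_s)$ of integers at least $2$. Write $|a|=\sum_ua_u$. A morphism from $a$ to $b=(b_1,\ldots,b_t)$ is a map $\phi\colon\{1,\ldots,s\}\to\{1,\ldots,t\}$ such that
\[e_v=b_v-\sum_{\phi(u)=v}a_u\geq0\quad\text{for all }v.\]
Let $\cC_\lambda$ be the full subcategory of objects which receive a morphism from $\lambda^+$.

Put $H=H_*(X)(-n)$, graded by weight. By Poincar\'e duality this is $H^*(X)$, and the fundamental class $[X]$ has weight zero. Define
\[R=\Sym(H)/([X]-1),\qquad M(a)=H^{\otimes s}\otimes R\,\big(-n(|a|-s)\big).\]
A morphism $\phi\colon a\to b$ gives a map
\[X^t\to X^s\times X^{|b|-|a|},\qquad x\mapsto(x\circ\phi;\ x_v\text{ repeated }e_v\text{ times for each }v).\]
Pushing forward in homology and multiplying the last $|b|-|a|$ factors into $R$ gives an $R$-linear map $M(b)\to M(a)$. It depends only on the cohomology ring of $X$.

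Let $M_w(a)$ be the weight $w$ part of $M(a)$. It vanishes unless $2n(|a|-s)\leq w$. As all $a_u\geq2$, this forces $|a|\leq w$. So the relative bar complex
\[\sC^w_p(\lambda)=\bigoplus_{\substack{a^0\to\cdots\to a^p\\a^0\notin\cC_\lambda}}M_w(a^p)\]
is finite-dimensional in each degree. Its differential is the alternating sum of the maps which omit one object. The last of these applies the map $M_w(a^p)\to M_w(a^{p-1})$, and the first is zero if $a^1\in\cC_\lambda$.

\begin{theorem}\label{symthm}
If $j+k\geq w$, there is an isomorphism of Hodge structures
\[\Gr_wH^i(W_{1^j\lambda}(X))\cong H_{w-i}(\sC^w_\bullet(\lambda)).\]
In particular, the stable cohomology in degree $i$ has associated graded $\bigoplus_{w=i}^{2i}H_{w-i}(\sC_\bullet^w(\lambda))$.
\end{theorem}

\begin{proof}
Put $N=j+k$ and $D=nN$. By \eqref{pd} we have $H^i(W_{1^j\lambda}(X))=\sH^i(W_{1^j\lambda}(X))$. For $|a|\leq N$, let $Z(a)=X^s\times\Sym^{N-|a|}X$. It maps to $\Sym^NX$ by $(x,z)\mapsto\sum_ua_ux_u+z$. A morphism $\phi\colon a\to b$ induces the map
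\[Z(b)\to Z(a),\qquad(x,z)\mapsto\Big(x\circ\phi,\ z+\sum_ve_vx_v\Big)\]
over $\Sym^NX$. Let $Z_p$ be the disjoint union of the $Z(a^p)$ over all chains $a^0\to\cdots\to a^p$ with $|a^p|\leq N$. Let $Z'_p$ be the part with $a^0\in\cC_\lambda$. These are simplicial projective varieties with pure terms, and $Z'_\bullet$ lies over the complement of $W_{1^j\lambda}(X)$.

The fibre of $Z_\bullet$ over a cycle $z$ is the nerve of the finite category of pairs $(a,x)$ with $\sum_ua_ux_u\leq z$. This category has a terminal object, obtained by listing the multiple points of $z$ with their multiplicities. If $z\notin W_{1^j\lambda}(X)$, this object lies in $\cC_\lambda$, so the fibre of $Z'_\bullet$ is contractible as well. Hence we have a resolution, and Proposition \ref{truncate} applies for all $p$.

It remains to identify the complex. We have
\[\sH^*(Z(a))=H^{\otimes s}\otimes\Sym^{N-|a|}(H)\,\big(-n(|a|-s)\big),\]
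and the quotient map $\Sym(H)\to R$ gives a map $\sH^*(Z(a))\to M(a)$ which is natural in $a$. The map $\Sym^q(H)\to R$ is an isomorphism in weights at most $q$, since a monomial of such weight has at most $q$ factors of positive weight. The weights of $R$ which contribute to $M_w(a)$ are at most
\[w-2n(|a|-s)\leq w-|a|\leq N-|a|.\]
So $\sH^w(Z(a))\cong M_w(a)$ for $|a|\leq N$, while $M_w(a)=0$ for $|a|>N$. Therefore $\sH^w(Z_\bullet\setminus Z'_\bullet)\cong\sC^w_\bullet(\lambda)$. The last statement follows from Lemma \ref{weights}.
\end{proof}

\begin{remark}
Theorem \ref{symthm} reproves Conjecture F for smooth projective varieties, with a weaker range than that of \cite{KMT}. It also shows that the stable Betti numbers depend only on $\lambda$ and the cohomology ring of $X$. The proof uses purity, so it does not apply to general manifolds.
\end{remark}

\begin{thebibliography}{KMT}

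\bibitem[AD]{AD} A. Aumonier and R. Das, \emph{Homological stability for the space of hypersurfaces with marked points}, arXiv:2312.03355.

\bibitem[Au]{Au} A. Aumonier, \emph{An h-principle for complements of discriminants}, arXiv:2112.00326.

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BDS]{BDS} M. Beltrametti, S. Di Rocco and A. Sommese, \emph{On generation of jets for vector bundles}, Rev. Mat. Complut. 12 (1999).

\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

\bibitem[DH]{DH} R. Das and S. Howe, \emph{Cohomological and motivic inclusion-exclusion}, arXiv:2204.04165.

\bibitem[GLS]{GLS} G.-M. Greuel, C. Lossen and E. Shustin, \emph{Introduction to singularities and deformations}, Springer, 2007.

\bibitem[Go]{Go} L. G\"ottsche, \emph{A conjectural generating function for numbers of curves on surfaces}, Comm. Math. Phys. 196 (1998).

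\bibitem[GS]{GS} H. Gillet and C. Soul\'e, \emph{Descent, motives and $K$-theory}, J. Reine Angew. Math. 478 (1996).

\bibitem[KMT]{KMT} A. Kupers, J. Miller and T. Tran, \emph{Homological stability for symmetric complements}, arXiv:1410.5497.

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[LT]{LT} J. Li and Y. Tzeng, \emph{Universal polynomials for singular curves on surfaces}, Compos. Math. 150 (2014).

\bibitem[MY]{MY} J. Mather and S. S.-T. Yau, \emph{Classification of isolated hypersurface singularities by their moduli algebras}, Invent. Math. 69 (1982).

\bibitem[Pe1]{Pe1} D. Petersen, \emph{A spectral sequence for stratified spaces and configuration spaces of points}, Geom. Topol. 21 (2017).

\bibitem[Pe2]{Pe2} D. Petersen, \emph{Cohomology of generalized configuration spaces}, Compos. Math. 156 (2020).

\bibitem[Re]{Re} J. V. Rennemo, \emph{Universal polynomials for tautological integrals on Hilbert schemes}, Geom. Topol. 21 (2017).

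\bibitem[To]{To} O. Tommasi, \emph{Stable cohomology of spaces of non-singular hypersurfaces}, Adv. Math. 265 (2014).

\bibitem[Tos]{Tos} P. Tosteson, \emph{Stable homology of strata of abelian differentials}, arXiv:2603.24563.

\bibitem[Tou]{Tou} J.-C. Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables I}, Ann. Inst. Fourier 18 (1968).

\bibitem[Va]{Va} V. A. Vassiliev, \emph{How to calculate homology groups of spaces of nonsingular algebraic projective hypersurfaces}, Proc. Steklov Inst. Math. 225 (1999).

\bibitem[VW]{VW} R. Vakil and M. M. Wood, \emph{Discriminants in the Grothendieck ring}, Duke Math. J. 164 (2015); arXiv:1208.3166.

\end{thebibliography}

\end{document}
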